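\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathbf m}
\newcommand{\h}{\mathbf h}
\newcommand{\kk}{\mathbf k}
\newcommand{\z}{\mathbf z}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{Pairs of quadrics with a square-root error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the smoothly weighted number of integer points of size $B$ on a non-singular intersection of two quadrics in $n\geq 9$ variables up to an error $O(B^{n/2+\ve})$. For $n\leq 16$ the Hardy--Littlewood main term suffices, and for larger $n$ there are explicit secondary terms. For boxes we obtain the best possible exponent in the error term when $n\geq 10$.
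\end{abstract}

\maketitle

\section{Introduction}

Since the work of Birch \cite{B}, pairs of quadratic forms have been the first test for any refinement of the circle method for systems of equations. Let $Q_i(\m)={}^t\m M_i\m$, $i=1,2$, be rational quadratic forms in $n$ variables which define a non-singular complete intersection. Let $W$ be a smooth function on $\R^n$, supported in a fixed compact set, with $W^{(j)}\ll_j H^j$ for some $H\geq1$. We study
$$
N(B)=\sum_{\substack{\m\in\Z^n\\Q_1(\m)=Q_2(\m)=0}}W\left(\frac{\m}{B}\right).
$$
Its expected size is $\mathfrak SJ_0(W)B^{n-4}$, where $\mathfrak S$ is the singular series and
$$
J_0(W)=\int_{\R^2}\int_{\R^n}W(\z)e\bigl(t_1Q_1(\z)+t_2Q_2(\z)\bigr)\dd\z\dd\mathbf t .
$$

Birch's method confirms this for $n\geq14$. Munshi \cite{M} reached $n\geq 11$ by a nested $\delta$-method. For $W$ supported away from Birch's singular locus his error term is
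\begin{equation}\label{munshi}
O\left(H^2B^{n-5+\ve}+H^{2n}B^{3n/4-41/32+\ve}\right).
\end{equation}
Li, Rydin Myerson and Vishe \cite{LRV} constructed a two-dimensional $\delta$-symbol. With it they save $B^{1/6-\ve}$ over the main term for even $n\geq10$ and $B^{1/15-\ve}$ for odd $n\geq 11$, and they treat $n=9$ under the generalized Lindel\"of hypothesis. Recently Kim and Yeon \cite{KY} used homogeneous dynamics to handle $R$ quadrics in at least $4R+1$ variables. For pairs this gives an error term $O(B^{n-4-\delta})$, with some $\delta>0$, for all $n\geq9$.

The aim of this paper is to bring the error term down to $B^{n/2+\ve}$, the square root of the number of vectors $\m$ in play.

\begin{theorem}\label{thm1}
For $n\geq9$ we have
$$
N(B)=\mathfrak SJ_0(W)B^{n-4}+O\left(H^nB^{n/2+\ve}+H^{n/2}B^{2(n-4)/3}\right).
$$
In particular the error is $O(H^nB^{n/2+\ve})$ for $9\leq n\leq16$.
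\end{theorem}

The support of $W$ may meet the singular locus. For $n=11$ and $H=1$ the saving over the main term is $B^{3/2-\ve}$, against $B^{1/32-\ve}$ in \eqref{munshi}.

When $n\geq17$ a square-root error term requires further main terms, which we now describe. The determinant of the pencil has distinct roots \cite[Proposition 2.1]{R}. Replacing the forms by independent rational linear combinations changes neither $N(B)$ nor $\mathfrak SJ_0(W)$. So we may assume that $M=M_2$ is a non-singular integer matrix and that $\Theta=M^{-1}M_1$ is an integer matrix. The characteristic polynomial $\Delta(T)$ of $\Theta$ has distinct roots $\theta_1,\dots,\theta_n$. To a rational function $\xi(T)$ with no pole at any $\theta_i$ we attach the quadratic form
$$
F_\xi(\m)={}^t\m M\xi(\Theta)\m .
$$
Its matrix $M\xi(\Theta)$ is symmetric, and $F_T=Q_1$, $F_1=Q_2$. Put $J(\xi)=J_0\bigl(We(-F_\xi)\bigr)$. For $\xi\in\Q(T)$ let $\gamma(\xi)$ be the mean value of the periodic function $e(F_\xi(\m))$ on $\Z^n$.

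We write $P_d$ for the polynomials of degree at most $d$, and $|f|$ for the largest absolute value of a coefficient of $f$. An element $\xi\in\Q(T)$ is always written as $y/x$, with $x,y$ coprime in the ring $\Z[T]$. We call $\max\{\deg x,\deg y-1\}$ the \emph{level} of $\xi$. Let
$$
\mathcal M_j(B)=B^{n-4}\sum_{\xi}\gamma(\xi)J(B^2\xi),\qquad \nu_j=\frac{(j+1)(n-4)}{2j+1},
$$
where $\xi=y/x$ runs modulo $P_1(\Z)$ over the functions of level $j$ with $|x|\leq B$ and $x$ coprime to $\Delta$. Thus $\mathcal M_0(B)$ is the usual main term, with the singular series cut off at $B$. Note that $\nu_j>n/2$ exactly when $n>8(j+1)$.

\begin{theorem}\label{thm2}
For $n\geq9$ we have
$$
N(B)=\sum_{0\leq j<n/8-1}\mathcal M_j(B)+O\left(H^nB^{n/2+\ve}\right).
$$
Each $\mathcal M_j(B)$ in this sum converges absolutely and is $O(H^{n/2}B^{\nu_j})$.
\end{theorem}

The next result shows that the second error term in Theorem~\ref{thm1} is needed whenever it exceeds the first.

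\begin{theorem}\label{thm3}
Let $n\geq17$ and fix $W$. There is a constant $c(W)$, given by a convergent product of local integrals, such that
$$
N(B)=\mathfrak SJ_0(W)B^{n-4}+(c(W)+o(1))B^{2(n-4)/3}.
$$
Suppose that $F_1,F_T,F_{T^2},F_{T^3}$ have a common non-trivial zero in every completion of $\Q$. Then, after a suitable change of variables in $\mathrm{GL}_n(\Q)$, there is a $W$ with $c(W)\neq0$.
\end{theorem}

The hypothesis holds, for instance, when $M$ and $\Theta$ are diagonal with entries $(-1)^i\binom{n-1}{i}$ and $i$ respectively ($0\leq i<n$), since $(1,\dots,1)$ is then a common zero. For $j\geq2$ we prove only the upper bound for $\mathcal M_j(B)$. We do not claim that the exponent $n/2$ is best possible, but it is the natural limit of an argument which takes absolute values on the minor arcs.

Our method also applies without a smooth weight.

\begin{theorem}\label{thm4}
Let $n\geq9$ and let $\mathcal P=\prod_{i=1}^n[c_i,d_i]$ be any box. Then
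$$
\#\{\m\in\Z^n\cap B\mathcal P:Q_1(\m)=Q_2(\m)=0\}=\mathfrak SJ_0(1_{\mathcal P})B^{n-4}+O\left(B^{n-5+\ve}+B^{n/2+\ve}\right).
$$
\end{theorem}

For $n\geq10$ the exponent is best possible. Indeed for $\mathcal P=[-1,1]^n$ the left side is constant as $B$ moves between consecutive integers, while a non-zero main term changes by $\gg B^{n-5}$.

Let us describe the strategy. We view a point $\alpha$ of the unit square as a linear polynomial, and approximate it by rational functions $y/x$ in the manner of Pad\'e. Level $0$ gives the classical major arcs. The exponential sum is also large on the arcs of positive level, and these produce the terms $\mathcal M_j(B)$. The bound for the exponential sum comes from Weyl differencing and the geometry of numbers, as in \cite{B} and \cite{D}. Kim and Yeon also work with a lattice height, and they obtain square-root cancellation for moments of order less than $8/n$. We need the first moment.

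The key step is an estimate for the number of approximants of any given level (Proposition~\ref{prop1}). We encode $y/x$ by the finite subscheme $x=y=0$ of $\mathbb P^1_\Z$ together with a linear form. This is an instance of Serre's correspondence between sections of rank two bundles and subschemes of codimension two (see \cite[Chapter I, \S5]{OSS}). The subschemes are counted by a formula of Lustig \cite{L}. At the real place we use vector fields modelled on the dressing transformations of integrable systems.

For pairs of quadrics in other settings we refer to Heath-Brown and Pierce \cite{HP}, to Vishe \cite{V} for function fields, and to Molla \cite{Mo} for number fields.

\section{Pad\'e approximation and Weyl differencing}

For use in Section~\ref{secondary} we allow a fixed periodic factor $\Phi(\m)$ in the definitions of $N(B)$ and $\gamma(\xi)$. The theorems concern $\Phi=1$. We fix an integer $D\geq n/\ve$, where $0<\ve<1$ is small. All polynomials have degree bounded in terms of $D$, and $B$ is large. Implied constants may depend on the forms, $\Phi$, $\ve$, $D$ and the constants in the hypotheses on $W$, but not on $H$ or $B$. With $\mathbb T=P_1(\R)/P_1(\Z)$ we have
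$$
N(B)=\int_{\mathbb T}S(\alpha)\dd\alpha,\qquad S(\alpha)=\sum_{\m\in\Z^n}\Phi(\m)W\left(\frac\m B\right)e(F_\alpha(\m)).
$$

For a pair of polynomials $v=(x,y)$ put
$$
\|v\|_\alpha=\max\{|x|/B,\;B|y-\alpha x|\},
$$
and for $\xi=y/x\in\Q(T)$ put $\|\xi\|_\alpha=\|(x,y)\|_\alpha$. We shall often use the relation $|fg|\asymp|f||g|$ for polynomials of bounded degree. If two integral pairs $v,v'$ are not proportional over $\Q(T)$, then
\begin{equation}\label{repel}
1\leq|xy'-x'y|=|x(y'-\alpha x')-x'(y-\alpha x)|\ll\|v\|_\alpha\|v'\|_\alpha .
\end{equation}

\begin{lemma}\label{weyl}
For every $\alpha$ there is a $\xi\in\Q(T)$, of some level $j\leq D$, such that $U=\|\xi\|_\alpha$ satisfies $U\ll B^{1/(2D+3)}$ and
$$
|S(\alpha)|^2\ll H^nB^{n+1}\times\begin{cases}U^{2j+1-n}&\text{if }U\leq1,\\ U^{n-2D-3}&\text{if }U>1.\end{cases}
$$
\end{lemma}

Let $d=2D+3$, and let $\lambda_1\leq\dots\leq\lambda_d$ be the successive minima of $L=P_D(\Z)\times P_{D+1}(\Z)$ for the norm $\|\cdot\|_\alpha$. The unit ball has volume $2^d/B$, so Minkowski's second theorem gives $\lambda_1\cdots\lambda_d\asymp B$. In particular $\lambda_1\ll B^{1/d}$, and a shortest vector has non-zero first component. Write this vector as $g\cdot(x,y)$ with $g\in\Z[T]$ and $x,y$ coprime, and take $\xi=y/x$. Then $U\asymp\lambda_1$. The vectors of $L$ which are proportional to $(x,y)$ over $\Q(T)$ form a sublattice of rank $D-j+1$. So \eqref{repel} gives
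\begin{equation}\label{minima}
\lambda_i\gg U\quad\text{for all }i,\qquad \lambda_i\gg U^{-1}\quad\text{for }i>D-j+1.
\end{equation}
In particular the $n$ largest minima are $\gg1$.

Put $A=2M\alpha(\Theta)$. Expanding $\Phi$ in additive characters, differencing once and applying Poisson summation, we get
$$
|S(\alpha)|^2\ll B^n\sum_{|\h|\ll B}\;\sum_{\kk\in\Z^n}\left(1+\frac{B|A\h-\kk|}{H}\right)^{-n-1}.
$$
Let $\mathcal N$ be the set of $(\h,\kk)\in\Z^{2n}$ with $|\h|\leq\delta B$ and $|A\h-\kk|\leq\delta/B$, where $\delta$ is a small constant. By the box principle, for $K\geq1$ there are $O(K^n\#\mathcal N)$ pairs with $|\h|\ll B$ and $|A\h-\kk|\leq K/B$. Hence $|S(\alpha)|^2\ll H^nB^n\#\mathcal N$.

For two elements of $\mathcal N$ the integer $\h.\kk'-\h'.\kk=\h.(\kk'-A\h')-\h'.(\kk-A\h)$ is less than $1$ in absolute value, so it vanishes. Thus $\mathcal N$ spans an isotropic subspace, of dimension at most $n$. Since $\Theta$ has distinct eigenvalues it has a cyclic vector $\mathbf c\in\Z^n$, that is, $\Q[\Theta]\mathbf c=\Q^n$. To $(\h,\kk)$ we attach the linear form
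$$
(x,y)\mapsto \kk.x(\Theta)\mathbf c-2\,{}^t\h My(\Theta)\mathbf c=(\kk-A\h).x(\Theta)\mathbf c-2\,{}^t\h M(y-\alpha x)(\Theta)\mathbf c .
$$
This embeds $\Z^{2n}$ linearly in the dual lattice $L^*$, and the elements of $\mathcal N$ go to vectors of dual norm $O(1)$. The minima of $L^*$ satisfy $\lambda_i^*\lambda_{d+1-i}\geq1$. Therefore
$$
\#\mathcal N\ll\prod_{i=1}^n\left(1+\frac1{\lambda_i^*}\right)\ll\lambda_{d-n+1}\cdots\lambda_d\ll\frac{B}{\lambda_1\cdots\lambda_{d-n}}.
$$
By \eqref{minima} the denominator is $\gg U^{d-n}$, and it is also $\gg U^{(D-j+1)-(D+j+2-n)}=U^{n-2j-1}$. This proves Lemma~\ref{weyl}.

\section{Counting the approximants}

Let
$$
\mu_j(X,Y)=\int_{\mathbb T}\#\{\xi=y/x\text{ of level }j:\ |x|\leq X,\ |y-\alpha x|\leq Y\}\dd\alpha .
$$
This section is devoted to the following bound.

\begin{proposition}\label{prop1}
Let $0\leq j\leq D$ and $C=X^{j+1}Y^j$. Then $\mu_j(X,Y)=0$ unless $X\geq1$ and $C\gg1$, and
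$$
\mu_j(X,Y)\ll C^{1+\ve}Y^2\left(1+CX^{-2}\right).
$$
\end{proposition}

For $v=(x,y)\in P_j\times P_{j+1}$ the resultant $\Res(v)$ is the determinant of the map
\begin{equation}\label{sylvester}
P_j\times P_{j-1}\to P_{2j},\qquad (a,b)\mapsto ax+by .
\end{equation}
It is absolutely irreducible and of bidegree $(j+1,j)$. It is unchanged by $y\mapsto y+ax$ for $a\in P_1$, and by the action of $\mathrm{SL}_2$ on $x,y$ viewed as binary forms of degrees $j,j+1$. If $y/x$ has level $j$ then $\Res(v)$ is a non-zero integer. This gives the first assertion of the proposition. Also $\mu_0(X,Y)\ll\sum_{q\leq X}q^2(Y/q)^2\leq XY^2$. For the rest of the section we assume $j\geq1$.

We first attach to $v$ a linear form $\ell_v$ on $P_{2j-1}$. We work over any commutative ring $k$ in which $\Res(v)$ is a unit. Regard $v$ as a column, put $v^\perp=(-y,x)$, and write $\res$ for the coefficient of $T^{-1}$. Let $g\in P_{2j-1}$. Inverting \eqref{sylvester} at $g$ and at $Tg$, we find rows $u_\pm$ with
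\begin{equation}\label{rows}
g=u_+v=u_-v,\qquad u_+\in k[T]^2,\qquad u_-\in T^{j-1}k[T^{-1}]\times T^{j-2}k[T^{-1}].
\end{equation}
Inverting it at $1$ and at $T^{2j}$ shows that $x,y$ generate the unit ideal of $k[T]$, and that $T^{-j}x,T^{-j-1}y$ generate the unit ideal of $k[T^{-1}]$. So $u_+-u_-=wv^\perp$ for a unique $w\in k[T,T^{-1}]$, and another choice in \eqref{rows} alters $w$ by an element of $k[T]+T^{-2}k[T^{-1}]$. We define
$$
\ell_v(g)=\res w .
$$
The coefficients of $\ell_v$ are regular functions on $\Res\neq0$. From the definition,
\begin{equation}\label{invariance}
\ell_{(\lambda x,\,\lambda'y+ax)}=(\lambda\lambda')^{-1}\ell_{(x,y)}\qquad(\lambda,\lambda'\in k^\times,\ a\in P_1).
\end{equation}

\begin{lemma}\label{cover}
Let $0<\eta\ll1$. The forms $\ell_v$, for real $v$ with $|v|\leq1$ and $\eta\leq|\Res(v)|\leq2\eta$, can be covered by $O(\eta^{-2-\ve})$ balls of radius $1$.
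\end{lemma}

We begin by showing that $|\Res|^{-\sigma}$ is locally integrable on $P_j(\R)\times P_{j+1}(\R)$ for $0<\sigma<1$. For $j=0$ we have $\Res=x$, and this is clear. Suppose it holds for $j-1$. Where the coefficient $x_j$ of $T^j$ in $x$ is non-zero, write $y=ax+y'$ with $a\in P_1$ and $y'\in P_{j-1}$. Then $(x,a,y')$ are local coordinates and $\Res(x,y)=\pm x_j^2\Res(y',x)$, so the induction hypothesis applies. The action of $\mathrm{SL}_2(\R)$ extends this to all points with $x\neq0$. The points with $x=0$ follow by scaling, because $\Res$ is homogeneous of degree $j+1=\dim P_j$ in $x$. Consequently, for fixed $t$,
\begin{equation}\label{sublevel}
\meas\Omega_t\ll\eta^{1-\ve},\qquad\text{where}\quad\Omega_t=\{v:|v|\leq t,\ \eta/t\leq|\Res(v)|\leq t\eta\}.
\end{equation}

Next we construct vector fields which translate $\ell_v$. Let $\phi$ be a linear combination of $T^{-1},\dots,T^{-2j}$. The matrix $E=-\phi\,vv^\perp$ has trace zero and $Ev=0$. Write $E=E_++E_-$, where $E_+$ has polynomial entries and $E_-$ involves only negative powers of $T$. Then
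$$
V_\phi(v)=E_+v=-E_-v
$$
is a pair of polynomials of degree at most $j$. So $V_\phi$ is a vector field on $P_j\times P_{j+1}$ whose coefficients are cubic forms in $v$. To differentiate $\ell_v$ along it we work over $\mathbb C[s]/(s^2)$. For $v_s=v+sV_\phi(v)$ the rows $u_+(1-sE_+)$ and $u_-(1+sE_-)$ satisfy \eqref{rows}. Since $E_+$ has trace zero, $v_s^\perp=v^\perp(1-sE_+)$. The difference of the two rows is therefore
$$
wv^\perp(1-sE_+)-su_-E=(w+s\phi g)v_s^\perp .
$$
Thus the derivative of $\ell_v$ along $V_\phi$ is the constant form $g\mapsto\res(\phi g)$, and every linear form arises in this way.

If $x$ and $y$ have a common root in $\mathbb C$, then $E_+v$ vanishes there too. Such $v$ are dense in the hypersurface $\Res=0$, so the derivative of $\Res$ along $V_\phi$ is divisible by $\Res$. It follows that there is a $\delta>0$, independent of $\eta$, such that for $|\phi|\leq1$ the flow of $V_\phi$ keeps $\Omega_2$ inside $\Omega_3$ up to time $\delta$. Hence $\ell(\Omega_3)$ contains the $\delta$-neighbourhood of $\ell(\Omega_2)$. It is now enough to prove that $\meas\ell(\Omega_3)\ll\eta^{-2-\ve}$.

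The three-dimensional group $\mathcal G$ of maps $(x,y)\mapsto(\lambda x,\lambda^{-1}y+ax)$ acts freely on $\Res\neq0$, and it fixes $\ell_v$ by \eqref{invariance}. Its generating fields $(x,-y)$, $(0,x)$, $(0,Tx)$ and the $2j$ fields $V_{T^{-i}}$ are therefore independent at every complex point with $\Res\neq0$. Their determinant is a form of degree $3(2j+1)$ which vanishes only where $\Res$ does. So it is a non-zero constant times $\Res^3$. This means that, up to a constant, $|\Res(v)|^{-3}\dd v$ is the product of Lebesgue measure in $\ell$ and a fixed right Haar measure on the orbits of $\mathcal G$. A fixed neighbourhood of the identity in $\mathcal G$ maps $\Omega_3$ into $\Omega_4$. So \eqref{sublevel} gives
$$
\meas\ell(\Omega_3)\ll\int_{\Omega_4}|\Res(v)|^{-3}\dd v\ll\eta^{-2-\ve},
$$
and Lemma~\ref{cover} follows.

We turn to the finite places. For a zero-dimensional closed subscheme $Z$ of $\mathbb P^1_\Z$, let $|Z|$ be the order of its coordinate ring. Let $\Lambda_Z$ be the lattice of those $g\in P_{2j-1}(\Z)=H^0(\mathcal O(2j-1))$ which vanish on $Z$. Its index is at most $|Z|$.

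\begin{lemma}\label{serre}
Let $\xi=y/x$ have level $j$, with $\deg x=j$. Put $v=(x,y)$, and let $Z$ be the common zero scheme of the sections $x$ of $\mathcal O(j)$ and $y$ of $\mathcal O(j+1)$. Then $|Z|=|\Res(v)|$, and $\ell_v$ lies in the dual lattice $\Lambda_Z^*$. The pair $(Z,\ell_v)$ determines $\xi$ modulo $P_1(\Z)$.
\end{lemma}

The two sections are coprime on both standard charts. So $Z$ is zero-dimensional and the Koszul complex
$$
0\to\mathcal O(-1)\to\mathcal O(j)\oplus\mathcal O(j-1)\to\mathcal O(2j)\to\mathcal O_Z(2j)\to0
$$
is exact. The line bundles here have no $H^1$, so $H^0(\mathcal O_Z(2j))$ is the cokernel of \eqref{sylvester}. This gives $|Z|=|\Res(v)|$. If $g\in\Lambda_Z$, then the rows in \eqref{rows} can be taken with integer coefficients. As $x,y$ are coprime in $\Z[T,T^{-1}]$, the Laurent polynomial $w$ is integral, and $\ell_v(g)\in\Z$.

For the last assertion, compare second entries in $u_+-u_-=wv^\perp$. As $\deg x=j$ we find $\ell_v(g)=\res(\bar yg/x)$, where $\bar y$ is an inverse of $y$ modulo $x$ in $\Q[T]$ and we expand at infinity. The pairing $\res(ff'/x)$ on $\Q[T]/(x)$ is perfect. Hence $\Q x$ is the set of $f\in P_j(\Q)$ with $\ell_v(fP_{j-1})=0$, and once $x$ is known $\ell_v$ determines $y$ modulo $x$. So any other pair with the same linear form is $(\lambda x,\lambda^{-1}y+ax)$ with $\lambda\in\Q^\times$ and $a\in P_1(\Q)$. Its resultant is $\lambda\Res(v)$. If it also has the same $Z$, then $\lambda=\pm1$, and changing signs we may take $\lambda=1$.

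It remains to show that $a$ is integral. Write $x=qx_0$ with $x_0$ primitive. By Gauss's lemma $b=qa$ is integral, and $bx_0$ lies in the ideal sheaf $(qx_0,y)$. As $x_0$ and $y$ are coprime, $b$ lies in the ideal sheaf $(q,y)$. No prime factor of $q$ divides $y$, so $y$ is not a zero divisor on $\mathbb P^1_{\Z/q\Z}$. There $b$ is therefore $y$ times a global section of $\mathcal O(-j)$, which must vanish. So $q\mid b$, and Lemma~\ref{serre} is proved.

\begin{lemma}\label{lustig}
There are $O(R^{2+\ve})$ schemes $Z$ with $|Z|\leq R$. For a non-zero $g\in P_{2j-1}(\Z)$, only $O(R^{1+\ve}|g|^\ve)$ of them have $g\in\Lambda_Z$.
\end{lemma}

Lustig \cite{L} proved the following. In a two-dimensional regular local ring with residue field of order $q$, the sum of $(\text{index})^{-s}$ over all ideals of finite index is $\prod_{i\geq1}(1-q^{i-1-is})^{-1}$. The sum of $|Z|^{-s}$, over the $Z$ supported in a given set of closed points, is the product of these factors over the set. The product over all the points above a prime $p$ is
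$$
\prod_{i\geq1}(1-p^{i-1-is})^{-1}(1-p^{i-is})^{-1}.
$$
The product of these over $p$ converges at $s=2+\ve$, which gives the first claim. For the second take $s=1+\ve$. The section $g$ vanishes at no more than $2j-1$ points above each prime $p\nmid g$, and each prime $p\mid g$ contributes a bounded factor. So the sum is $O(|g|^\ve)$, and the lemma follows.

We can now prove Proposition~\ref{prop1}. Let $\mathcal A(X,Y)$ be the number of $\xi$ of level $j$, modulo $P_1(\Z)$, such that $|x|\leq X$ and $|y-\alpha x|\leq Y$ for some $\alpha\in P_1(\R)$. We claim that
\begin{equation}\label{count}
\mathcal A(X,Y)\ll C^\ve\left(CX^2+C^2\right).
\end{equation}
One of $j+1$ fixed elements of $\mathrm{SL}_2(\Z)$ makes the top coefficient of $x$ non-zero, and it changes $X$ and $Y$ by bounded factors. So we may count only the $\xi$ with $\deg x=j$.

Consider those with $R\leq|\Res(v)|<2R$, where $R\ll C$ is a power of $2$. The pair $v'=(x/X,(y-\alpha x)/Y)$ has $|v'|\leq1$ and $\Res(v')=\Res(v)/C$. Also $\ell_v=\rho\ell_{v'}$ with $\rho=(XY)^{-1}$. By Lemma~\ref{cover} all the $\ell_v$ lie in $O((C/R)^{2+\ve})$ balls of radius $\rho$. Take a non-negative majorant of the unit ball whose Fourier transform is supported in $|g|\leq1$. Poisson summation then shows that any ball of radius $\rho$ contains
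$$
\ll|Z|\rho^{2j}\,\#\{g\in\Lambda_Z:|g|\leq\rho^{-1}\}
$$
points of $\Lambda_Z^*$. Non-zero $g$ occur only if $XY\geq1$. In that case there are $O(\rho^{-2j})$ of them, and $|g|\leq XY\leq C$. By Lemmas~\ref{serre} and \ref{lustig} the number of $\xi$ under consideration is
$$
\ll\left(\frac CR\right)^{2+\ve}R\rho^{2j}\left(R^{2+\ve}+\rho^{-2j}R^{1+\ve}C^\ve\right).
$$
Since $C^3\rho^{2j}=CX^2$, summing over $R$ gives \eqref{count}.

For a given $\xi$, the set of $\alpha\in P_1(\R)$ with $|y-\alpha x|\leq Y$ has measure $O(Y^2/|x|^2)$. So $\mu_j(X,Y)\ll\sum(Y/X')^2\mathcal A(X',Y)$, the sum being over $X'=X,X/2,\dots$. Inserting \eqref{count} we obtain geometric series, and Proposition~\ref{prop1} follows.

\section{The character sum and the integral}

Put
$$
I(\tau)=\int_{\R^n}W(\z)e(F_\tau(\z))\dd\z,\qquad S_\xi(\alpha)=B^n\gamma(\xi)I\bigl(B^2(\alpha-\xi)\bigr).
$$
The integral of $S_\xi(\alpha)$ over $\alpha\in P_1(\R)$ is $B^{n-4}\gamma(\xi)J(B^2\xi)$. We first show that $S_\xi$ approximates $S$ near $\xi$.

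\begin{lemma}\label{approx}
Let $\xi=y/x$ have level at most $D$, and suppose that $U=\|\xi\|_\alpha\leq B^{-\ve}/H$. Then $x$ is coprime to $\Delta$, and $S(\alpha)=S_\xi(\alpha)+O(1)$.
\end{lemma}

If $x(\theta_i)=0$, then $y(\theta_i)$ is a non-zero algebraic integer all of whose conjugates are $O(U/B)$. This is impossible, so $x(\Theta)$ is invertible. We have
$$
F_\xi(\m+x(\Theta)\h)=F_\xi(\m)+2\,{}^t\m My(\Theta)\h+F_{xy}(\h).
$$
So if $q$ is a period of $\Phi$ and $\Pi=qx(\Theta)$, then $\Phi e(F_\xi)$ is periodic modulo $\Pi\Z^n$. Poisson summation gives
$$
S(\alpha)=B^n\sum_{\kk\in\Z^n}\gamma_\kk\int_{\R^n}W(\z)e\left(B^2F_{\alpha-\xi}(\z)-B\kk.\Pi^{-1}\z\right)\dd\z,
$$
with $\gamma_\kk\ll1$ and $\gamma_{\mathbf 0}=\gamma(\xi)$. Let $\kk\neq\mathbf 0$, and let $k_i$ be its largest coordinate in absolute value. Let $\partial$ be differentiation along the $i$-th column of $\Pi/B$, a vector of length $O(U)$. Applied to the phase, $\partial$ gives $-k_i+O(U)$, $\partial^2$ gives $O(U^2)$, and $\partial^3$ gives $0$. Also $\partial^aW\ll_a(HU)^a$. Integrating by parts, we see that the integral is $O_a((HU/|\kk|)^a)$ for every $a$. The lemma follows.

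\begin{lemma}\label{size}
Let $2j+2\leq n$, let $\xi=y/x$ have level $j$ with $x$ coprime to $\Delta$, and put $U=\|\xi\|_\alpha$. Then
\begin{align}
|\gamma(\xi)|^2&\ll\frac{|\Res(x,y)|}{|\det x(\Theta)|},\label{gauss}\\
|I(B^2(\alpha-\xi))|^2&\ll\frac{|\det x(\Theta)|}{|\Res(x,y)|}\,H^nB^{1-n}U^{2j+1-n}.\label{fresnel}
\end{align}
Consequently $|S_\xi(\alpha)|^2\ll H^nB^{n+1}U^{2j+1-n}$. The bound \eqref{fresnel} holds for all $B\geq1$ and all real $(x,y)\in P_j\times P_{j+1}$ with $\Res(x,y)\det x(\Theta)\neq0$, where $U=\|(x,y)\|_\alpha$.
\end{lemma}

Differencing once, we bound $|\gamma(\xi)|^2$ by a constant times the density of the $\h\in\Z^n$ with $2M\xi(\Theta)\h\in\Z^n$. Up to a factor $|\det2M|$, this is at most the density of the kernel of $y(\Theta):\Z^n\to\Z^n/x(\Theta)\Z^n$. That density is the order of the cokernel divided by $|\det x(\Theta)|$. The order of the cokernel is at most
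$$
[\Z^n:\Z[\Theta]\mathbf c]\cdot\#\bigl(\Z[T]/(x,y)\bigr)\ll|Z|=|\Res(x,y)|.
$$
(The proof of the last equality in Lemma~\ref{serre} needs neither $\deg x=j$ nor $j\geq1$.) This gives \eqref{gauss}.

For the integral, diagonalize $F_\tau$ orthogonally, and apply Parseval's formula in the variables whose coefficient is at least $1$ in absolute value. By Cauchy's inequality and Plancherel's theorem, any partial Fourier transform of $W$ has $L^1$-norm $O(H^{n/2})$. The singular values of $M\tau(\Theta)$ are comparable to the numbers $|\tau(\theta_i)|$. So
$$
|I(\tau)|^2\ll H^n\prod_{i=1}^n(1+|\tau(\theta_i)|)^{-1}.
$$
Put $x'=x/(BU)$, $y'=B(y-\alpha x)/U$ and $\delta_i=|x'(\theta_i)|+|y'(\theta_i)|$, and order the roots so that $\delta_1\leq\dots\leq\delta_n$. Then
$$
|I(B^2(\alpha-\xi))|^2\ll\frac{H^n|\det x(\Theta)|}{(BU)^n\delta_1\cdots\delta_n},\qquad\Res(x,y)=BU^{2j+1}\Res(x',y').
$$
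Compose \eqref{sylvester} with evaluation at $\theta_1,\dots,\theta_{2j+1}$. Hadamard's inequality then gives $\Res(x',y')\ll\delta_1\cdots\delta_{2j+1}$. Since $\max\{|x'|,|y'|\}=1$, Lagrange interpolation gives $\delta_i\gg1$ for $i\geq j+2$. Hence $\Res(x',y')\ll\delta_1\cdots\delta_n$, and \eqref{fresnel} follows.

\section{The error term}\label{error}

Call $j$ \emph{small} if $n>8(j+1)$. Put $U_0=B^{-\ve}/H$. Let $\mathfrak M$ be the set of $\alpha\in\mathbb T$ such that $\|\xi\|_\alpha\leq U_0$ for some $\xi$ of small level, and let $\mathfrak m$ be its complement. Theorem~\ref{thm2} follows at once from the next result.

\begin{proposition}\label{prop2}
We have
$$
\int_{\mathfrak m}|S(\alpha)|\dd\alpha\ll H^nB^{n/2+O(\ve)},\qquad\int_{\mathfrak M}S(\alpha)\dd\alpha=\sum_{j\text{ small}}\mathcal M_j(B)+O(H^nB^{n/2}).
$$
For small $j$ the series $\mathcal M_j(B)$ converges absolutely and is $O(H^{n/2}B^{\nu_j})$.
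\end{proposition}

Put
$$
\Psi_j(U)=H^{n/2}B^{(n+1)/2}U^{j+(1-n)/2}.
$$
This is the bound for $|S|$ in the first case of Lemma~\ref{weyl}, and also the bound for $|S_\xi|$ in Lemma~\ref{size}. We sort the pairs $(\alpha,\xi)$ by the level $j$ and by the dyadic range $U/2<\|\xi\|_\alpha\leq U$. Put $C=BU^{2j+1}$. By Proposition~\ref{prop1} only ranges with $C\gg1$ occur, and
\begin{equation}\label{measure}
\mu_j(BU,U/B)\ll C^\ve U^{2j+3}B^{-1}\qquad\text{for }U\ll B^{1/(2D+3)}.
\end{equation}
For $U\leq1$ it follows that
\begin{equation}\label{block}
\begin{split}
\Psi_j(U)\mu_j(BU,U/B)&\ll H^{n/2}B^{(n-1)/2}U^{3j+(7-n)/2}C^\ve\\
&=H^{n/2}B^{\nu_j}C^{\frac{6j+7-n}{4j+2}+\ve}.
\end{split}
\end{equation}

For $\alpha\in\mathfrak m$ take $\xi$ as in Lemma~\ref{weyl}. There are three cases.

Suppose first that $U>1$. By Lemma~\ref{weyl} and \eqref{measure}, the range contributes
$$
\ll H^{n/2}B^{n/2+2\ve}U^{n/2}\left(\frac{U^{2D+3}}{B}\right)^{1/2}\ll H^{n/2}B^{n/2+3\ve},
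$$
because $U^{2D+3}\ll B$ and $D\geq n/\ve$.

Suppose next that $U\leq1$ and $j$ is not small. The bound \eqref{block} is monotonic in $C$, and $1\ll C\leq B$. So it is $O(H^{n/2}(B^{\nu_j}+B^{(n-1)/2+\ve}))$, and here $\nu_j\leq n/2$.

In the remaining case $j$ is small and $U_0<U\leq1$. Then \eqref{block} is
\begin{equation}\label{between}
\ll H^{n/2}B^{(n-1)/2+\ve}U_0^{-n/2}\ll H^nB^{(n-1)/2+n\ve}.
\end{equation}
There are $O(\log B)$ ranges in all, so the first estimate of the proposition is proved.

Now let $j$ be small. Unfolding gives
$$
\mathcal M_j(B)=\int_{\mathbb T}\sum_\xi S_\xi(\alpha)\dd\alpha,
$$
where $\xi$ runs over all functions of level $j$ with $|x|\leq B$ and $x$ coprime to $\Delta$. We estimate this with absolute values inside. By Lemma~\ref{size} and Proposition~\ref{prop1}, a range with $U>1$ contributes
$$
\ll\Psi_j(U)\mu_j(B,U/B)\ll H^{n/2}B^{(n-1)/2+\ve}U^{3j+(5-n)/2+\ve}.
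$$
The exponent of $U$ is negative, so these ranges give $O(H^{n/2}B^{(n-1)/2+\ve})$ in total. The exponent of $C$ in \eqref{block} is negative too, so the ranges with $U\leq1$ give $O(H^{n/2}B^{\nu_j})$. This proves the last assertion.

By \eqref{between}, the part with $\|\xi\|_\alpha>U_0$ is $O(H^nB^{n/2})$. For $\alpha\in\mathfrak M$ there is, by \eqref{repel}, exactly one $\xi$ of small level with $\|\xi\|_\alpha\leq U_0$. It has $|x|\leq B$, and Lemma~\ref{approx} applies to it. So the remaining parts, summed over small $j$, give $\int_{\mathfrak M}S(\alpha)\dd\alpha+O(1)$. Proposition~\ref{prop2} follows.

To deduce Theorem~\ref{thm1}, note that $\mathfrak S$ is the sum of $\gamma(\xi)$ over $\xi\in P_1(\Q)/P_1(\Z)$. By \eqref{gauss}, a term with denominator $q$ is $O(q^{(1-n)/2})$. So the terms with $q>B$ sum to $O(B^{(7-n)/2})$. Also $J_0(W)\ll H^{n/2}$ by \eqref{fresnel}. Hence
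$$
\mathcal M_0(B)=\mathfrak SJ_0(W)B^{n-4}+O(H^{n/2}B^{(n-1)/2}).
$$
Since $\nu_j\leq2(n-4)/3$ for $j\geq1$, Theorem~\ref{thm1} follows.

\section{The secondary term}\label{secondary}

We now prove Theorem~\ref{thm3}. As $\nu_2<\nu_1$ and $n/2<\nu_1$, it is enough to evaluate $\mathcal M_1(B)$. We take $\Phi=\prod_p\Phi_p$, where $\Phi_p$ is locally constant on $\Z_p^n$, invariant under $\Z_p^\times$, and equal to $1$ for almost all $p$. Put $s=(n-4)/6$.

For $r=r_1T+r_0$ and $y\in P_2$ we have $\Res(r,y)=r_1^2y(-r_0/r_1)$, with a suitable sign convention. For $r\neq0$ choose $y_r$ with $\Res(r,y_r)=1$, and put $\xi_r=y_r/r$. Modulo $P_1$ this is well defined, and $\xi_{\lambda r}=\lambda^{-3}\xi_r$. If $r$ is integral and primitive we take $y_r$ integral, and then $y_r,r,Tr$ is a basis of $P_2(\Z)$. So the functions of level $1$ are, without repetition,
$$
\xi=\kappa\xi_r+\beta,\qquad\kappa\in\Q_{>0},\quad r\in P_1(\Z)\text{ primitive},\quad\beta\in P_1(\Q).
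$$
If $q$ is the least common denominator of $\kappa$ and $\beta$, then $x=qr$ and $\Res(x,y)=q^3\kappa$. We omit throughout the $r$ with $\det r(\Theta)=0$.

For $p\leq\infty$ let $\psi_p$ be the standard character of $\Q_p$, with $\psi_\infty(t)=e(-t)$. Put $\Phi_\infty=W$, extend each $\Phi_p$ by zero, and let
$$
\gamma_p(\xi)=\int_{\Q_p^n}\Phi_p(\z)\psi_p(F_\xi(\z))\dd\z,\qquad J_p(\xi)=\int_{P_1(\Q_p)}\gamma_p(\xi+\beta)\dd\beta .
$$
Then $J_\infty=J$ and $\gamma=\prod_{p<\infty}\gamma_p$. For finite $p$ the last integral is a sum over $P_1(\Q_p)/P_1(\Z_p)$.

We use the Weil index $\omega_p(F)$ of a non-degenerate quadratic form $F$ over $\Q_p$; see \cite{We}. It is a root of unity depending only on the equivalence class of $F$, and $\prod_{p\leq\infty}\omega_p(F)=1$ if $F$ is rational. If $p$ is odd and the inverse of the matrix of $F$ is integral, then $\int_{\Z_p^n}\psi_p(F)=\omega_p(F)|\det F|_p^{-1/2}$. Define
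$$
G_p(\kappa,r)=\overline{\omega_p(\kappa F_r)}\,|\det r(\Theta)|_p^{-1/2}J_p(\kappa\xi_r).
$$
This satisfies
\begin{equation}\label{homog}
G_p(\lambda^3\kappa,\lambda r)=|\lambda|_p^{-n/2}G_p(\kappa,r).
\end{equation}

\begin{lemma}\label{local}
We have $G_\infty(1,r)\ll(1+|r|)^{-3}$. For finite $p$, primitive $r\in P_1(\Z_p)$ and $|\kappa|_p=p^{-k}$ we have
$$
|\kappa|_p^s\,|G_p(\kappa,r)|\leq C_p(1-p^{-5})^{-1}p^{-5|k|/3},
$$
with $C_p=1$ for almost all $p$. This remains true with absolute values inside the sum over $\beta$. If $k=0$ then $G_p(\kappa,r)=1+O(p^{-5})$.
\end{lemma}

Apply \eqref{fresnel} with $B=1$ to $v=(r,y_r)$. As $\Res(v)=1$ we have $\|v\|_\alpha\gg\max\{|r|,|r|^{-2}\}$. The set where $\|v\|_\alpha\leq U$ has measure $O(U^2/|r|^2)$. Hence
$$
G_\infty(1,r)\ll|r|^{-2}\max\{|r|,|r|^{-2}\}^{(7-n)/2},
$$
which gives the first claim.

There are at most $p^{2i}$ classes $\beta$ for which $\kappa$ and $\beta$ have least common denominator $p^i$, and here $i\geq\max\{0,-k\}$. For each of them the proof of \eqref{gauss}, carried out over $\Z_p$, gives
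$$
|\gamma_p(\kappa\xi_r+\beta)|\leq C_pp^{(3i+k-ni)/2}|\det r(\Theta)|_p^{1/2}.
$$
Summing over $i$ gives the second claim, since $n\geq17$.

For the third we may suppose that $p\nmid2\det M$ and $\Phi_p=1$, and we need to show that the term $\beta=0$ contributes exactly $1$. If $p\mid r_1$, then $r(\Theta)\in\mathrm{GL}_n(\Z_p)$ and all three factors equal $1$. Otherwise we may take $y_r=r_1^{-2}$. Then the matrix of $\kappa F_{\xi_r}$ has integral inverse, and the substitution $\z\mapsto r_1r(\Theta)\z$ takes this form to $\kappa F_r$. So $\gamma_p(\kappa\xi_r)=\omega_p(\kappa F_r)|\det r(\Theta)|_p^{1/2}$. This proves the lemma.

Let $\mathcal M_1^\star(B)$ be the series $\mathcal M_1(B)$ without the restriction $q|r|\leq B$, and put $X=(B^2\kappa)^{1/3}$. The product formulas and \eqref{homog} give
$$
\frac{\mathcal M_1^\star(B)}{B^{2(n-4)/3}}=\sum_{\kappa\in\Q_{>0}}\frac{\kappa^{-s}}{X^2}\sum_{r\text{ primitive}}G_\infty\left(1,\frac rX\right)\prod_{p<\infty}G_p(\kappa,r).
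$$
We have $\sum_{r\neq0}(1+|r|/X)^{-3}\ll X^2$ for all $X>0$. So Lemma~\ref{local} provides a summable majorant in $(\kappa,q)$ which does not depend on $B$, and we may let $B\to\infty$ term by term. For fixed $\kappa$ and $q$ we have $X=o(B/q)$. Hence $\mathcal M_1^\star(B)-\mathcal M_1(B)=o(B^{2(n-4)/3})$.

For fixed $\kappa$ the product over $p$ converges uniformly in $r$. Every $G_p$ is bounded, and continuous off the null set $\det r(\Theta)=0$. Since primitive vectors are equidistributed in residue classes and in expanding regions, the term indexed by $\kappa$ tends to
$$
\int_{P_1(\R)}G_\infty(1,r)\dd r\;\prod_{p<\infty}|\kappa|_p^s\int_{r\text{ primitive}}G_p(\kappa,r)\dd r .
$$
The $p$-adic integral is unchanged when $\kappa$ is multiplied by the cube of a unit, by \eqref{homog}. It is unchanged by the square of a unit because $\Phi_p$ is invariant. So it depends only on $|\kappa|_p$, and the sum over $\kappa$ is an Euler product. We obtain the asymptotic formula of Theorem~\ref{thm3}, with $c=\prod_{p\leq\infty}\sigma_p$, where
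$$
\sigma_\infty=\int_{P_1(\R)}G_\infty(1,r)\dd r,\qquad\sigma_p=\int_{\Q_p^\times}|\kappa|_p^s\int_{r\text{ primitive}}G_p(\kappa,r)\dd r\dd^\times\kappa=1+O(p^{-5/3}).
$$
Here $\Z_p^\times$ has measure $1$.

\begin{lemma}\label{nonzero}
Let $p\leq\infty$. If $F_1,F_T,F_{T^2},F_{T^3}$ have a common non-trivial zero over $\Q_p$, then $\sigma_p\neq0$ for some $\Phi_p$.
\end{lemma}

For finite $p$, averaging $\Phi_p$ over $\Z_p^\times$ does not change $\sigma_p$, so we may ignore the invariance condition. Substituting $r=r_1(T-t)$ and $k=\kappa r_1^{-3}$, we see that $\sigma_p$ is a positive multiple of
\begin{equation}\label{cone}
\iint_{\Q_p^2}\overline{\omega_p(kF_{T-t})}\;J_p\left(\frac k{T-t}\right)\frac{|k|_p^{s-1}\dd k\dd t}{|\Delta(t)|_p^{1/2}}.
\end{equation}
Put $K=\Q_p[T]/(\Delta)$, so that $J_p$ is a function on $K/P_1$. The pairing $\sum_i\xi(\theta_i)f(\theta_i)/\Delta'(\theta_i)$ identifies $K/P_1$ with the dual of $P_{n-3}$, and it takes $1/(T-t)$ to $f\mapsto-f(t)/\Delta(t)$. So \eqref{cone} is an integral over the cone on a rational normal curve. This cone is smooth away from the origin, with local coordinates $(k,t)$. The measure in \eqref{cone} gives mass $O(\rho^s)$ to the ball of radius $\rho$.

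Over $\overline{\Q}$ the four forms are simultaneously diagonal, with Vandermonde coefficients. They therefore define a smooth irreducible variety which lies in no coordinate hyperplane. Its $\Q_p$-points are Zariski dense, so there is a common zero $\z_1$ which is a cyclic vector for $\Theta$. Choose $t_0\in\Z$ with $\Delta(t_0)\neq0$. Put $\z_0=(\Theta-t_0)\z_1$, scaled to be integral if $p<\infty$.

Let $\pi(\z)$ be the linear form $\xi\mapsto F_\xi(\z)$ on $K$. Since $\z_0$ is cyclic, $\pi$ is a local isomorphism at $\z_0$. The form $g_0=\pi(\z_0)$ vanishes on $P_1$, and
\begin{equation}\label{tangent}
g_0\left(\frac1{T-t}\right)=(t-t_0)^2F_{1/(T-t)}(\z_1).
\end{equation}
Changing variables by $\pi$ and applying Fourier inversion in $\beta$, we can make $J_p$ the Fourier transform of any test function on the dual of $K/P_1$ with support near $g_0$. Fix a test function $f$ supported near $0$, with $\hat f\geq0$ and $\hat f(0)>0$. Put $\xi_0=1/(T-t_0)$. For every $\lambda\in\Q_p$ we can then arrange that
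$$
J_p(\xi)=\psi_p(g_0(\xi))\,\hat f(\xi-\lambda\xi_0).
$$

Let $\lambda$ tend to infinity through squares, and fix a small $\delta>0$. The part of \eqref{cone} with $|\xi-\lambda\xi_0|>\delta|\lambda|_p$ decays faster than any power of $|\lambda|_p$. On the rest put $k=\lambda+k'$ and $t=t_0+t'/\lambda$, so that $|\xi-\lambda\xi_0|\asymp|k'|_p+|t'|_p$. For fixed $k',t'$ we have $g_0(\xi)\to0$ by \eqref{tangent}. By dominated convergence, $|\lambda|_p^{2-s}$ times \eqref{cone} tends to
$$
\overline{\omega_p(F_{T-t_0})}\,|\Delta(t_0)|_p^{-1/2}\iint\hat f(k'\xi_0+t'\xi_0^2)\dd k'\dd t'\neq0 .
$$
This proves Lemma~\ref{nonzero}.

Applying the lemma at $\infty$ and at finitely many primes, we find $W$ and $\Phi$ with $c\neq0$. Now $\Phi$ is a function on some $(\Z/q\Z)^n$ which is invariant under units. So it is a linear combination of indicator functions of cyclic subgroups, that is, of lattices $A\Z^n\subset\Z^n$. The count over $A\Z^n$ is the count, with $\Phi=1$, for the forms $Q_i(A\m)$ and the weight $W(A\z)$. For at least one of these $A$ the secondary coefficient is non-zero. The proof of Theorem~\ref{thm3} is complete.

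\section{Sharp cuts}

To prove Theorem~\ref{thm4} we take $\Phi=1$, and define $S$, $I$ and $S_\xi$ with $1_{\mathcal P}$ in place of $W$. Consider a box with sides at most $L_i$, where $1\leq L_i\ll B$. Differencing and the box principle (as in \cite[Chapter 13]{D}) give
\begin{equation}\label{boxweyl}
\Bigl|\sum_{\m\in\text{box}}e(F_\alpha(\m))\Bigr|^2\ll(\log B)^nL_1\cdots L_n\,\#\left\{\h:|h_i|\leq L_i,\ \mathrm{dist}((A\h)_i,\Z)\leq L_i^{-1}\right\},
\end{equation}
with $A=2M\alpha(\Theta)$ as before. So Lemma~\ref{weyl} holds with $(\log B)^n$ in place of $H^n$. Let $\mathfrak M_0$ be the set of $\alpha$ with $\|\xi\|_\alpha\leq B^{-\ve}$ for some $\xi$ of level $0$. The three cases in Section~\ref{error}, with the second now applied to all $j\geq1$, give
$$
\int_{\mathbb T\setminus\mathfrak M_0}|S(\alpha)|\dd\alpha\ll B^{O(\ve)}\left(B^{n/2}+B^{2(n-4)/3}\right).
$$
This is acceptable, since $2(n-4)/3<n-5$.

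On $\mathfrak M_0$ write $\alpha=a/q+t/B^2$, with $\xi=a/q$ in lowest terms. Put $R=q\max\{1,|t|\}$, so that $R\leq B^{1-\ve}$. We claim that
\begin{equation}\label{boxapprox}
S(\alpha)-S_\xi(\alpha)\ll q^{-1}R^{(5-n)/2}B^{n-1+O(\ve)}.
\end{equation}
Take $H=B^{1-\ve}/R$ and $W=\prod w_i(z_i)$. Here $w_i$ equals $1$ on $[c_i,d_i]$, decreases smoothly to $0$ within distance $1/H$ on either side, and has $w_i^{(j)}\ll_jH^j$. Lemma~\ref{approx} applies to this $W$. Moreover $W-1_{\mathcal P}$ is an average of indicator functions of disjoint unions of $2n$ bounded boxes, each having one side at most $1/H$. So it suffices to prove the bound in \eqref{boxapprox} for $S$ and $S_\xi$ separately, when $\mathcal P$ is replaced by such a thin box. Say the thin side is the first.

The matrix $Mt(\Theta)$ has at least $n-1$ singular values $\asymp|t|$. After deleting its first row and column at least $n-3$ such values remain. Apply \eqref{boxweyl} with $L_1=RB^\ve$ and $L_i\asymp B$ for $i\geq2$. Both $|t|/B$ and $1/L_i$ are $O(B^{-\ve}/q)$. So every $\h$ which is counted satisfies
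$$
2Ma(\Theta)\h\equiv\mathbf 0\bmod q,\qquad(Mt(\Theta)\h)_i\ll B\quad(i\geq2).
$$
By the proof of \eqref{gauss} the congruence has $O(q)$ solutions modulo $q$. In each class there are $O(L_1/q)$ choices for $h_1$, and then $O((B/q)^2(B/R)^{n-3})$ choices for the other coordinates. This gives the required bound for $S$.

The continuous analogue of \eqref{boxweyl}, with $z_1$ fixed, shows that the integral over the thin box is $O(H^{-1}(1+|t|)^{(3-n)/2+\ve})$. As $\gamma(a/q)\ll q^{(1-n)/2}$, the same bound holds for $S_\xi$. This proves \eqref{boxapprox}.

For $n\geq9$ it follows that
$$
\int_{\mathfrak M_0}|S(\alpha)-S_\xi(\alpha)|\dd\alpha\ll B^{n-5+O(\ve)}\sum_{q\leq B}q^{(7-n)/2}\int_{|t|\leq B}(1+|t|)^{(5-n)/2}\dd t\ll B^{n-5+O(\ve)}.
$$
For the box $\mathcal P$ itself, differencing gives $I(t)\ll(1+|t|)^{(1-n)/2+\ve}$. Completing the sum over $q$ and the integral over $t$, we get
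$$
\int_{\mathfrak M_0}S_\xi(\alpha)\dd\alpha=\mathfrak SJ_0(1_{\mathcal P})B^{n-4}+O\left(B^{(n-1)/2+O(\ve)}\right).
$$
Theorem~\ref{thm4} follows.

\end{document}
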